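\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[bookmarks=false]{hyperref}
\usepackage{parskip}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Schro}{\text{Schr\"{o}dinger}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\argmin}{argmin}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\title[Mirror Langevin approximation with an arbitrary target]{Mirror Langevin Approximation to Schr\"odinger Bridges with an Arbitrary Target}
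\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the small temperature limit of the Markov operators of the $\Schro$ bridge between two different marginals, with no regularity assumption on the Brenier map. The source has a continuous positive density on a bounded convex set, and the target is any compactly supported probability measure. The chain that alternately samples the two conditional laws of the bridge converges to a reversible Markov process built from the Hessian measure of the Brenier potential. The semigroups converge in operator norm, uniformly in the target. The limit is the Mirror Langevin diffusion when the Brenier map is smooth, and it jumps across the discontinuities of that map. It follows that the local convergence rate of the Sinkhorn algorithm is $1-\lambda_1\eps+o(\eps)$, where $\lambda_1$ is twice the spectral gap of the limit. We also deduce that, for every target, the Brenier potential is continuously differentiable under changes of the two marginal densities, and that its derivative solves a linearized Monge--Amp\`ere equation.
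\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $\Omega\subset\R^d$ be a bounded open convex set, and let $\mu$ be a probability measure with a continuous positive density $f$ on $\Ob$. Let $\nu$ be any compactly supported probability measure on $\R^d$. Write $\Pi(\mu,\nu)$ for the set of couplings and $H$ for relative entropy. The static $\Schro$ bridge from $\mu$ to $\nu$ at temperature $\eps$ is
\[
\pi_\eps:=\argmin_{\pi\in\Pi(\mu,\nu)}\left\{\frac{1}{2\eps}\int|x-y|^2\,d\pi+H(\pi|\mu\otimes\nu)\right\}.
\]
Sampling its two conditional laws in turn gives a stationary Markov chain $X_0,Y_0,X_1,Y_1,\dots$. The transition operator of $(X_k,k\geq0)$ is
\begin{equation}\label{eq:Q}
Q_\eps w(x):=\E_{\pi_\eps}\big[\,\E_{\pi_\eps}[w(X)|Y]\,\big|\,X=x\big].
\end{equation}
This operator is also the linearization of one iteration of the Sinkhorn algorithm at its fixed point.

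For equal marginals with a sufficiently regular density on $\R^d$, Agarwal, Harchaoui, Mulcahy and Pal \cite{AHMP25} proved that the conditional expectation operators of the bridge have a derivative at $\eps=0$, namely the Langevin generator. For different marginals, let $\nabla\varphi$ be the Brenier map from $\mu$ to $\nu$. When it is a smooth diffeomorphism, the natural replacement for the Langevin diffusion is the \textbf{Mirror Langevin diffusion} \cite{ZPFP20,DKPS23,MP25}
\begin{equation}\label{eq:MLD}
dY_t=\frac12\nabla\log f(X_t)\,dt+\sqrt{\nabla^2\varphi(X_t)}\,dB_t,\qquad Y_t=\nabla\varphi(X_t).
\end{equation}
For a general target this equation has no meaning. The Brenier map is discontinuous as soon as the support of $\nu$ is disconnected, and $\nabla^2\varphi$ is only a matrix-valued measure.

We show that a limit nevertheless exists for every $\nu$. Let $\Sigma$ be the jump set of $\nabla\varphi$, let $y^\pm$ be the two traces of $\nabla\varphi$ on $\Sigma$, and let $\widetilde\nabla^2\varphi$ be the sum of the absolutely continuous and Cantor parts of $\nabla^2\varphi$. Write $M[b]:=b^TMb$. For smooth $v:\R^d\to\R$, set
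\begin{equation}\label{eq:form}
\cE(v\circ\nabla\varphi)=\int_\Omega f\;\widetilde\nabla^2\varphi\,[\nabla v(\nabla\varphi)]
+\int_\Sigma\frac{(v(y^+)-v(y^-))^2}{|y^+-y^-|}\,f\,d\cH^{d-1}.
\end{equation}
We prove that this form is closable in $L^2(\nu)$, and that the closure of $\frac12\cE$ is the Dirichlet form of a Markov process on the support of $\nu$. We call it the \textbf{Mirror Langevin process} and denote its generator by $L$. The first term of \eqref{eq:form} gives the diffusion \eqref{eq:MLD}. The second makes the process jump between $y^-$ and $y^+$.

Identify $v\in L^2(\nu)$ with $v\circ\nabla\varphi\in L^2(\mu)$, and let $P$ be the orthogonal projection onto such functions. Theorems \ref{thm:main} and \ref{thm:process} show that, for all $t,R>0$,
\begin{equation}\label{eq:headline}
\lim_{\eps\downarrow0}\ \sup_{\nu:\ \nu(|y|\leq R)=1}\ \big\|Q_\eps^{\lfloor t/2\eps\rfloor}-e^{tL}P\big\|_{L^2(\mu)\to L^2(\mu)}=0.
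\end{equation}
Thus the approximate semigroup property of \cite{AHMP25} extends to different marginals. The target may be discrete, singular or supported on a fractal. It may also be an empirical measure, with no relation between the sample size and $\eps$.

There are two further consequences. The first concerns computation. All eigenvalues of $\eps^{-1}(I-Q_\eps)$ converge, so the local convergence rate of the Sinkhorn algorithm is
\[
1-\lambda_1\eps+o(\eps),
\]
where $\lambda_1>0$ is the spectral gap of $-2L$ (Corollary \ref{cor:sinkhorn}). The second concerns unregularized optimal transport. Perturb the marginals to $(1+sh)\mu$ and $(1+sk)\nu$. Theorem \ref{thm:linear} shows that the Brenier potential is continuously differentiable in $s$, as an element of $L^2(\mu)$, and that its derivative at $s=0$ solves
\begin{equation}\label{eq:LMA}
-2L\dot\varphi=k\circ\nabla\varphi-Ph.
\end{equation}
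This is the linearized Monge--Amp\`ere equation. It holds here even though $\varphi$ need not be $C^1$ or strictly convex.

The main difficulty is an approximation problem. The operators $Q_\eps$ lead naturally to the space of all $w$ whose distributional gradient has finite energy in the metric $\nabla^2\varphi$. One must show that each such $w$ can be approximated, with no loss of energy, when $\varphi$ is replaced by a nearby convex function. For general degenerate coefficients, smooth functions need not be dense in the space of finite energy \cite{Zhi98}. Theorem \ref{thm:recovery} shows that this gap never occurs for a Hessian. Its proof constructs the approximations from the solutions of perturbed optimal transport problems.

\textbf{Discussion on Mirror Langevin Approximations.}
The closest results are those of Mulcahy and Pal \cite{MP25,MP26}, who compare $\pi_\eps$ in relative entropy with couplings built from \eqref{eq:MLD}. The more recent paper assumes that both marginals are smooth and strongly log-concave, and that $\varphi$ has bounded third and fourth derivatives. Berman \cite{Ber20} and Deb, Kim, Pal and Schiebinger \cite{DKPS23} study the scaling limit of the Sinkhorn iterates for smooth data. The jump term in \eqref{eq:form} is absent in all these settings. For general targets, Chizat, Delalande and Va\v{s}kevi\v{c}ius \cite{CDV24} prove global contraction rates $1-c\eps^2$ for the Sinkhorn algorithm, and $1-c\eps$ when $\mu$ is log-concave. Corollary \ref{cor:sinkhorn} gives the exact constant in the local rate.

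The linearization of optimal transport is known for smooth data \cite{Loe05,GS24} and for finitely supported targets \cite{KMT19}. For arbitrary targets, Delalande and M\'erigot \cite{DM23} prove stability estimates through a strong convexity inequality for the Kantorovich functional. To our knowledge, differentiability was not known in this generality. Forms related to \eqref{eq:form} appear in the work of Shenfeld and van Handel \cite{SvH22} on mixed volumes of nonsmooth convex bodies.

Several ideas in the proof come from elsewhere. The Cram\'er--Rao and Brascamp--Lieb inequalities were applied together to the conditional laws of the bridge by Chewi and Pooladian \cite{CP23}. Lemma \ref{lem:transport} is modeled on Loeper's comparison of the $H^{-1}$ and Wasserstein distances \cite{Loe06}, and uses the generalized geodesics of \cite{AGS05}. Lemma \ref{lem:cofactor} uses the mechanism behind Aubin's inequalities for energy functionals in K\"ahler geometry \cite{Aub84}. Optimal transport was used to identify Sobolev spaces, in a different setting, in \cite{AGS14}.

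We obtain no rate in \eqref{eq:headline}. Our argument needs a bounded source, so it does not cover the fully supported marginals of \cite{AHMP25,MP26}.

\textbf{Outline of the paper.}
Section \ref{sec:prelim} defines the energy of a function relative to a convex potential and collects the facts we need about the bridge. Section \ref{sec:main} proves the convergence of the Dirichlet forms, Theorem \ref{thm:main}, together with the approximation result behind it, Theorem \ref{thm:recovery}. Section \ref{sec:applications} derives \eqref{eq:headline}, the rate of the Sinkhorn algorithm, and \eqref{eq:LMA}.

\section{Preliminaries}\label{sec:prelim}
Fix $\Omega$ and $R>0$ throughout. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|_p$ for the inner product and norms with respect to Lebesgue measure on $\Omega$. A function on $\Omega$ is called smooth if it extends smoothly to a neighborhood of $\Ob$.

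\begin{assumption}\label{ass:main}
The probability measure $\mu$ has a density $f\in C(\Ob)$ with $\min f>0$. The probability measure $\nu$ is supported in $\{|y|\leq R\}$.
\end{assumption}

Let $\cC$ be the set of convex $R$-Lipschitz functions on $\Ob$. For $\varphi\in\cC$ put $\varphi^*(y):=\max_{x\in\Ob}\{x\cdot y-\varphi(x)\}$. Then $\varphi(x)=\max_{|y|\leq R}\{x\cdot y-\varphi^*(y)\}$ on $\Ob$. Uniform convergence in $\cC$ implies a.e.\ convergence of gradients.

By Brenier's theorem there is a potential $\varphi\in\cC$, unique up to a constant, with $(\nabla\varphi)_\#\mu=\nu$. Uniqueness and the Arzel\`a--Ascoli theorem give the following stability property:
\begin{itemize}
\item[(S)] If $\varphi_n\in\cC$, $f_n\to f$ uniformly, and $(\nabla\varphi_n)_\#(f_n\,dx)\to\nu$ weakly, then $\varphi_n\to\varphi$ uniformly after adding constants.
\end{itemize}

For $\varphi\in\cC$, the distribution $\nabla^2\varphi$ is a positive semidefinite matrix-valued measure on $\Omega$. Integration along lines shows that $\Delta\varphi(\Omega)\leq C(\Omega,R)$. Let $\cD_\varphi$ be the set of $w\in L^2(\Omega)$ whose distributional gradient has the form
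\[
\nabla w=(\nabla^2\varphi)\,\xi,\qquad\text{with }\xi\text{ a Borel vector field and }\int_\Omega\nabla^2\varphi[\xi]<\infty.
\]
For such $w$, define the \textbf{energy measure} $\Gamma_\varphi(w):=\nabla^2\varphi[\xi]$ and put $J_\varphi(w):=\Gamma_\varphi(w)(\Omega)$. Set $J_\varphi=+\infty$ outside $\cD_\varphi$. If $\varphi$ and $w$ are smooth and $\nabla^2\varphi>0$, then $\Gamma_\varphi(w)=(\nabla^2\varphi)^{-1}[\nabla w]\,dx$.

The Riesz representation theorem gives, for open $U\subset\Omega$,
\begin{equation}\label{eq:dual}
\Gamma_\varphi(w)(U)=\sup_{b\in C_c^\infty(U;\R^d)}\left\{-2\int w\Div b\,dx-\int\nabla^2\varphi[b]\right\}.
\end{equation}
It also shows that $w\in\cD_\varphi$ exactly when this supremum is finite for $U=\Omega$.

\begin{lemma}\label{lem:basic}
Let $\varphi\in\cC$ and $w\in L^2(\Omega)$.
\begin{itemize}
\item[(1)] Suppose that $\varphi_n\to\varphi$ uniformly in $\cC$ and $w_n\to w$ as distributions. Then $J_\varphi(w)\leq\liminf J_{\varphi_n}(w_n)$. If $\sup_nJ_{\varphi_n}(w_n)<\infty$, then for every nonnegative $\chi\in C(\Ob)$,
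\[
\int\chi\,d\Gamma_\varphi(w)\leq\liminf_{n\to\infty}\int\chi\,d\Gamma_{\varphi_n}(w_n).
\]
\item[(2)] If $w\in\cD_\varphi$, there are smooth $\varphi_r\in\cC$, $w_r$ and $e_r\geq0$ such that $\varphi_r\to\varphi$ uniformly and $w_r\to w$ in $L^2$ as $r\downarrow0$, and
\[
(b\cdot\nabla w_r)^2\leq e_r\,\nabla^2\varphi_r[b]\quad(b\in\R^d),\qquad\int_\Omega e_r\,dx\leq(1-r)^{-d}J_\varphi(w).
\]
\item[(3)] If $\int_\Omega w\,dx=0$, then $\|w\|_2^2\leq C(\Omega,R)J_\varphi(w)$. Moreover, any sequence with $\|w_n\|_2+J_{\varphi_n}(w_n)$ bounded, for some $\varphi_n\in\cC$, is precompact in $L^2(\Omega)$.
\item[(4)] If $v:\R^d\to\R$ is Lipschitz, then $J_\varphi(v\circ\nabla\varphi)\leq C(\Omega,R)\,\mathrm{Lip}(v)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
For fixed $b$, the expression in \eqref{eq:dual} is continuous under the convergence in (1). This gives lower semicontinuity on each open set. Apply it to the sets $\{\chi>t\}$ and integrate in $t$, using Fatou's lemma.

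For (2), fix a probability density $\eta\in C_c^\infty(\Omega)$, and put $\kappa_r(x,x')=r^{-d}\eta((x'-(1-r)x)/r)$. By convexity of $\Omega$, the function $\kappa_r(x,\cdot)$ has compact support in $\Omega$ for each $x\in\Ob$. Let $\varphi_r$, $w_r$ and $e_r$ be the integrals of $\kappa_r(x,\cdot)$ against $\varphi$, $w$ and $\Gamma_\varphi(w)$. Then
\[
\nabla w_r=(1-r)\int\kappa_r\,(\nabla^2\varphi)\xi,\qquad\nabla^2\varphi_r=(1-r)^2\int\kappa_r\,\nabla^2\varphi.
\]
The first inequality is Cauchy--Schwarz. The second follows from $\int\kappa_r(x,x')\,dx\leq(1-r)^{-d}$.

For (3), suppose that $x,x+z\in\Omega$. Then
\[
|w_r(x+z)-w_r(x)|^2\leq\int_0^1\nabla^2\varphi_r(x+\tau z)[z]\,d\tau\int_0^1e_r(x+\tau z)\,d\tau\leq2R|z|\int_0^1e_r(x+\tau z)\,d\tau.
\]
Integrating in $x$ and letting $r\downarrow0$ gives $\int_{\Omega\cap(\Omega-z)}|w(x+z)-w(x)|^2dx\leq2R|z|J_\varphi(w)$. Hence
\[
\iint_{\Omega\times\Omega}\frac{|w(x)-w(x')|^2}{|x-x'|^{d+1/2}}\,dx\,dx'\leq C(\Omega,R)J_\varphi(w).
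\]
This implies the first claim. The second follows because $H^{1/4}(\Omega)$ embeds compactly in $L^2(\Omega)$ \cite[Theorem 7.1]{DPV12}.

For smooth $v$ we have $J_{\varphi_r}(v\circ\nabla\varphi_r)\leq\mathrm{Lip}(v)^2\Delta\varphi_r(\Omega)$. Thus (4) follows from (1) and mollification of $v$.
\end{proof}

In particular, $\cD_\varphi$ is a Hilbert space with squared norm $\|w\|_2^2+J_\varphi(w)$. When $\varphi$ is the Brenier potential from $\mu$ to $\nu$, we define
\[
\cE(w):=\int_\Omega f\,d\Gamma_\varphi(w)\quad\text{for }w\in\cD_\varphi,\qquad\cE(w):=+\infty\quad\text{otherwise.}
\]
This agrees with \eqref{eq:form}. Indeed, the jump part of $\nabla^2\varphi$ is $|y^+-y^-|\,\mathbf n\otimes\mathbf n\,\cH^{d-1}|_\Sigma$, where $\mathbf n=(y^+-y^-)/|y^+-y^-|$. By the chain rule in $BV$ \cite[Theorem 3.96]{AFP00}, for $w=v\circ\nabla\varphi$ we may take $\xi=\nabla v(\nabla\varphi)$ off $\Sigma$, and $\xi=(v(y^+)-v(y^-))\,\mathbf n/|y^+-y^-|$ on $\Sigma$.

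We turn to the $\Schro$ bridge. It has the form \cite{Nut22}
\[
\pi_\eps(dx,dy)=\mu(dx)\,p_x(dy),\qquad p_x(dy)=\exp\left(\frac{x\cdot y-\varphi_\eps(x)-\psi_\eps(y)}{\eps}\right)\nu(dy).
\]
The entropic potentials are unique up to opposite additive constants, and they satisfy
\begin{equation}\label{eq:system}
\varphi_\eps(x)=\eps\log\int e^{(x\cdot y-\psi_\eps(y))/\eps}\,\nu(dy),\qquad\psi_\eps(y)=\eps\log\int e^{(x\cdot y-\varphi_\eps(x))/\eps}\,\mu(dx).
\end{equation}
Differentiation gives $\nabla\varphi_\eps(x)=\E_{p_x}[Y]$ and $\nabla^2\varphi_\eps(x)=\eps^{-1}\Cov_{p_x}(Y)$. So $\varphi_\eps$ is a smooth element of $\cC$. We normalize both $\varphi_\eps$ and $\varphi$ to have Lebesgue integral zero over $\Omega$.

The operator $Q_\eps$ is compact and self-adjoint on $L^2(\mu)$, with $0\leq Q_\eps\leq I$. Its rescaled Dirichlet form is
\begin{equation}\label{eq:Eeps}
\cE_\eps(w):=\frac1\eps\int w\,(I-Q_\eps)w\,d\mu=\frac1\eps\min_{v\in L^2(\nu)}\E_{\pi_\eps}\big[(w(X)-v(Y))^2\big].
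\end{equation}
The minimum is attained at $v(Y)=\E[w(X)|Y]$.

\begin{lemma}\label{lem:cramer}
Let $w\in L^2(\Omega)$ and $v\in L^2(\nu)$. Define
\[
\widetilde w(x):=\int v\,dp_x,\qquad e(x):=\frac1\eps\int(w(x)-v(y))^2\,p_x(dy).
\]
Then $\Gamma_{\varphi_\eps}(\widetilde w)\leq e\,dx$ and $|w-\widetilde w|^2\leq\eps e$.
\end{lemma}
\begin{proof}
We have $\nabla\widetilde w=\eps^{-1}\Cov_{p_x}(v(Y),Y)$ and $\Var_{p_x}(v)\leq\eps e(x)$. Cauchy--Schwarz gives $(b\cdot\nabla\widetilde w)^2\leq e\,\nabla^2\varphi_\eps[b]$, and the first claim follows from \eqref{eq:dual}. The second is Jensen's inequality.
\end{proof}

Finally, we recall two classical results. The first is the Brascamp--Lieb inequality \cite{BL76}. If $V$ is smooth and convex on $\Ob$, and $m$ is the probability density on $\Omega$ proportional to $e^{-V}$, then
\begin{equation}\label{eq:BL}
\Var_m(w)\leq\int m\,d\Gamma_V(w)\qquad\text{for smooth }w\in\cD_V.
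\end{equation}
The case of a degenerate Hessian follows by adding $\delta|x|^2$ to $V$, which only decreases $\Gamma_V(w)$, and letting $\delta\downarrow0$.

The second is due to McCann \cite[Section 4]{McC97}. Let $\psi$ be a finite convex function on $\R^d$, and take its Hessian in the pointwise sense of Alexandrov. Then
\begin{equation}\label{eq:area}
\int u(\nabla\psi)\det\nabla^2\psi\,dy\leq\int u\,dx\qquad\text{for Borel }u\geq0.
\end{equation}
If $\nabla\psi$ pushes a density $\sigma$ to a density $\varrho$, then $\sigma=\varrho(\nabla\psi)\det\nabla^2\psi$ holds $\sigma$-a.e.

\section{Approximation of the Schr\"odinger Bridge by the Mirror Langevin Process}\label{sec:main}
The main result of this section is that $\cE_\eps$ converges to $\cE$ in the sense of Mosco, with compactness. The marginals may vary with the temperature.

\begin{theorem}\label{thm:main}
Let $(\mu_n,\nu_n)$ and $(\mu,\nu)$ satisfy Assumption \ref{ass:main}. Suppose that $f_n\to f$ uniformly, $\nu_n\to\nu$ weakly, and $\eps_n\to0$. Let $\cE_n$ be the form \eqref{eq:Eeps} for $(\mu_n,\nu_n,\eps_n)$.
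\begin{itemize}
\item[(1)] If $w_n\to w$ weakly in $L^2(\Omega)$, then $\cE(w)\leq\liminf\cE_n(w_n)$. If in addition $\sup_n\cE_n(w_n)<\infty$, then $w_n\to w$ strongly.
\item[(2)] For every $w\in\cD_\varphi$ there are $w_n\to w$ in $L^2(\Omega)$ with $\cE_n(w_n)\to\cE(w)$.
\end{itemize}
\end{theorem}

Three cases show what the limit looks like.

If $\nu=\mu$, then $\varphi=|x|^2/2$ up to a constant, and $\cE(w)=\int|\nabla w|^2d\mu$. The limit is the Langevin diffusion reflected at $\partial\Omega$.

If $\nu$ is supported on finitely many points $y_i$, let $\Sigma_{ij}$ be the common facet of the cells sent to $y_i$ and $y_j$. The limit is a pure jump process, with
\[
\cE(v\circ\nabla\varphi)=\sum_{i<j}\frac{(v(y_i)-v(y_j))^2}{|y_i-y_j|}\int_{\Sigma_{ij}}f\,d\cH^{d-1}.
\]
Up to sign and normalization, this is the Hessian of semi-discrete optimal transport found in \cite{KMT19}.

If $\mu$ is uniform on $(0,1)$ and $\nu$ is uniform on $[0,\frac12]\cup[\frac12+\ell,1+\ell]$, then $\nabla^2\varphi=dx+\ell\delta_{1/2}$. Both terms are now present:
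\begin{equation}\label{eq:example}
\cE(w)=\int_{(0,1)\setminus\{1/2\}}(w')^2\,dx+\frac1\ell\left(w(\tfrac12+)-w(\tfrac12-)\right)^2.
\end{equation}
The limit is a snapping out Brownian motion \cite{Lej16}.

Part (2) of Theorem \ref{thm:main} rests on the following statement about convex functions.

\begin{theorem}\label{thm:recovery}
Let $\varphi\in\cC$.
\begin{itemize}
\item[(1)] Let $\varphi_n\in\cC$ be smooth and converge uniformly to $\varphi$. For every $w\in\cD_\varphi$ there are smooth $w_n\to w$ in $L^2(\Omega)$ with $J_{\varphi_n}(w_n)\to J_\varphi(w)$.
\item[(2)] The functions $v\circ\nabla\varphi$, with $v\in C^\infty(\R^d)$, are dense in $\cD_\varphi$.
\end{itemize}
\end{theorem}

We prepare for its proof with two lemmas. A dilation reduces Theorem \ref{thm:recovery} to the case $|\Omega|=1$, which we assume until that theorem is proved.

Fix $\varphi\in\cC$ and let $\sigma:=(\nabla\varphi)_\#dx$. Fix $h\in C(\Ob)$ with $\int h\,dx=0$. For $s>0$ with $s\|h\|_\infty\leq1/2$, let $\varphi^s\in\cC$ be the Brenier potential from $(1-sh)\,dx$ to $\sigma$, normalized by $\int(\varphi^s-\varphi)\,dx=0$. By (S), $\varphi^s\to\varphi$ uniformly as $s\downarrow0$. Define
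\begin{equation}\label{eq:gap}
v_s:=\varphi^*-(\varphi^s)^*,\qquad G_s:=\int(\varphi-\varphi^s)(1-sh)\,dx+\int v_s\,d\sigma.
\end{equation}
Thus $G_s$ measures how far $\varphi$ is from being optimal in the perturbed Kantorovich problem. The first lemma bounds it from below using an arbitrary function of finite energy.

\begin{lemma}\label{lem:transport}
For every $u\in\cD_\varphi$,
\[
\liminf_{s\downarrow0}s^{-2}G_s\geq\ip uh-\tfrac12J_\varphi(u).
\]
\end{lemma}
\begin{proof}
\textbf{Step 1.} We construct $(X,X',Y)$ with $X\sim dx$, $X'\sim(1-sh)\,dx$ and $Y=\nabla\varphi(X)=\nabla\varphi^s(X')$, such that $X_\theta:=(1-\theta)X+\theta X'$ satisfies
\begin{equation}\label{eq:jac}
\E\big[\chi(X_\theta)(1-sh(X'))^{-\theta}\big]\leq\int_\Omega\chi\,dx\qquad\text{for all }\theta\in[0,1]\text{ and Borel }\chi\geq0.
\end{equation}
Suppose first that $\sigma$ has a density. Let $\nabla\psi_0$ and $\nabla\psi_1$ be the Brenier maps from $\sigma$ to $dx$ and to $(1-sh)\,dx$. Take $Y\sim\sigma$, $X=\nabla\psi_0(Y)$ and $X'=\nabla\psi_1(Y)$, and put $\psi_\theta=(1-\theta)\psi_0+\theta\psi_1$. The Monge--Amp\`ere equations and the log-concavity of the determinant give
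\[
\det\nabla^2\psi_\theta\geq\sigma\,(1-sh(\nabla\psi_1))^{-\theta}\qquad\sigma\text{-a.e.}
\]
Hence \eqref{eq:jac} follows from \eqref{eq:area}.

For general $\sigma$, mollify $\sigma$ and take a weak subsequential limit of the resulting triples. The pairs $(X,Y)$ and $(X',Y)$ remain optimal couplings, so $Y=\nabla\varphi(X)=\nabla\varphi^s(X')$. Inequality \eqref{eq:jac} passes to the limit for continuous $\chi$, and then holds for Borel $\chi$.

By \eqref{eq:jac}, each $X_\theta$ has a density bounded by $M_s:=1+s\|h\|_\infty$. The identities $X\cdot Y=\varphi(X)+\varphi^*(Y)$ and $X'\cdot Y=\varphi^s(X')+(\varphi^s)^*(Y)$ show that
\begin{equation}\label{eq:bregman}
G_s=\E\big[\varphi(X')-\varphi(X)-\nabla\varphi(X)\cdot(X'-X)\big].
\end{equation}

\textbf{Step 2.} We claim that
\begin{align}
\left|\int_0^1\E[u(X_\theta)-u(X)]\,d\theta\right|^2&\leq\frac{M_s}2J_\varphi(u)\,G_s,\label{eq:seg1}\\
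\sup_{\theta\in[0,1]}\big(\E|u(X_\theta)-u(X')|\big)^2&\leq M_sJ_\varphi(u)\,\E\big[(\nabla\varphi(X')-\nabla\varphi(X))\cdot(X'-X)\big].\label{eq:seg2}
\end{align}
Take $\varphi_r,u_r,e_r$ from Lemma \ref{lem:basic}(2), and put $Z=X'-X$. Then
\begin{align*}
\left|\int_0^1\E[u_r(X_\theta)-u_r(X)]\,d\theta\right|^2&=\left|\E\int_0^1(1-\theta)\,Z\cdot\nabla u_r(X_\theta)\,d\theta\right|^2\\
&\leq\E\int_0^1(1-\theta)\,e_r(X_\theta)\,d\theta\ \cdot\ \E\int_0^1(1-\theta)\,\nabla^2\varphi_r(X_\theta)[Z]\,d\theta.
\end{align*}
The first factor is at most $\frac12M_s(1-r)^{-d}J_\varphi(u)$. By Taylor's formula, the second is the right side of \eqref{eq:bregman} with $\varphi_r$ in place of $\varphi$. All the $X_\theta$ have bounded densities, so we may let $r\downarrow0$ to get \eqref{eq:seg1}. The same argument without the weight $1-\theta$ gives \eqref{eq:seg2}.

\textbf{Step 3.} We compute the left side of \eqref{eq:seg1}. The difference between the two sides of \eqref{eq:jac} defines a nonnegative measure $\omega$ on $\Omega$. Its density is at most one, and its mass is $1-\int(1-sh)^{1-\theta}dx=O(s^2)$. Therefore, for every $N$,
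\[
\int|u|\,d\omega\leq N\,O(s^2)+\|u\mathbf 1_{|u|>N}\|_2\,O(s).
\]
So $\int u\,d\omega=o(s)$, uniformly in $\theta$. Expanding the weight in \eqref{eq:jac} now gives
\[
\E[u(X_\theta)-u(X)]=-\theta s\,\E[u(X_\theta)h(X')]+o(s).
\]
We have $\nabla\varphi(X)=\nabla\varphi^s(X')$, and $\nabla\varphi^s\to\nabla\varphi$ a.e. Hence the right side of \eqref{eq:seg2} tends to zero, and $\E[u(X_\theta)h(X')]\to\ip uh$ uniformly in $\theta$. Substituting in \eqref{eq:seg1},
\[
|\ip uh|\leq\big(2M_sJ_\varphi(u)\,s^{-2}G_s\big)^{1/2}+o(1)\leq\tfrac12M_sJ_\varphi(u)+s^{-2}G_s+o(1).\qedhere
\]
\end{proof}

The second lemma bounds an energy by a finite difference. The finite difference is continuous under uniform convergence of the potentials, which is what we will need.

\begin{lemma}\label{lem:cofactor}
Let $\phi\in\cC$ be smooth. Let $\psi_1$ be a smooth convex function on $\R^d$ whose gradient takes values in $\Ob$. Put $v=\phi^*-\psi_1$ and
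\[
\phi_\theta(x):=\max_{|y|\leq R}\{x\cdot y-\phi^*(y)+\theta v(y)\}.
\]
Then $w:=v\circ\nabla\phi$ is smooth, and for $0<\theta<1$,
\[
\frac{\theta^2}2(1-\theta)^{d-1}J_\phi(w)\leq\int_\Omega(\phi_\theta-\phi-\theta w)\,dx.
\]
\end{lemma}
\begin{proof}
We have $w=x\cdot\nabla\phi-\phi-\psi_1(\nabla\phi)$. Thus $w$ is smooth, and $\nabla w=(\nabla^2\phi)\xi$ with $\xi=x-\nabla\psi_1(\nabla\phi)$. We may assume that $\nabla^2\phi>0$. Otherwise, replace $\phi$ by $(1-\delta)\phi+\delta c|x|^2$, where $c|x|^2\in\cC$ and $c>0$; both sides of the inequality converge as $\delta\downarrow0$.

Then $U:=\nabla\phi(\Omega)$ is open, and $\psi_0:=\phi^*$ is smooth on $U$. For $0<\tau<1$, the function $\psi_\tau:=(1-\tau)\psi_0+\tau\psi_1$ is convex on $\R^d$ and has positive definite Hessian on $U$. Since $\Omega$ is convex, $\nabla\psi_\tau$ maps $U$ into $\Omega$. Hence $(y,\tau)\mapsto(\nabla\psi_\tau(y),\tau)$ is a diffeomorphism from $U\times(0,1)$ onto an open set $O\subset\Omega\times(0,1)$.

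At $x=\nabla\psi_\tau(y)$, the maximum defining $\phi_\tau(x)$ is attained at $y$. So $(x,\tau)\mapsto\phi_\tau(x)$ is smooth on $O$, with
\[
\partial_\tau\phi_\tau(x)=v(y),\qquad\partial_\tau^2\phi_\tau(x)=(\nabla^2\psi_\tau(y))^{-1}[\nabla v(y)].
\]
For a unit vector $b$ and a positive definite matrix $M$, the number $(\cof M)[b]=(\det M)M^{-1}[b]$ is the determinant of $M$ restricted to $b^\perp$. It is therefore increasing in $M$. Since $\nabla^2\psi_\tau\geq(1-\tau)\nabla^2\psi_0$, a change of variables gives
\begin{align*}
\int_\Omega\mathbf 1_O\,\partial_\tau^2\phi_\tau\,dx&=\int_U(\cof\nabla^2\psi_\tau)[\nabla v]\,dy\\
&\geq(1-\tau)^{d-1}\int_U(\cof\nabla^2\psi_0)[\nabla v]\,dy=(1-\tau)^{d-1}J_\phi(w).
\end{align*}
For every $x\in\Omega$, the function $\tau\mapsto\phi_\tau(x)$ is convex, with value $\phi(x)$ and derivative $w(x)$ at zero. Consequently,
\[
\phi_\theta-\phi-\theta w\geq\int_0^\theta(\theta-\tau)\,\mathbf 1_O\,\partial_\tau^2\phi_\tau\,d\tau.
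\]
Integrating over $\Omega$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recovery}]
Write $J=J_\varphi$, and define
\[
J^+(w):=\inf\Big\{\limsup_{n\to\infty}J_{\varphi_n}(w_n):\ w_n\text{ smooth},\ w_n\to w\text{ in }L^2\Big\}.
\]
A diagonal argument shows that the infimum is attained and that $J^+$ is lower semicontinuous on $L^2$. By Lemma \ref{lem:basic}(1), $J\leq J^+$. We must prove the reverse inequality.

Fix $h$ as above. By Lemma \ref{lem:basic}(3), there is a unique $w_h\in\cD_\varphi$ of mean zero with $J(w_h,u)=\ip hu$ for all $u\in\cD_\varphi$. Here $J(\cdot,\cdot)$ is the bilinear form of $J$. We will show that $(\varphi^s-\varphi)/s$ converges to $w_h$, and then use Lemma \ref{lem:cofactor} to bound $J^+(w_h)$.

\textbf{Step 1.} We interpolate between $\varphi$ and $\varphi^s$. With $v_s$ from \eqref{eq:gap}, and $\theta\in[0,1]$, define
\[
\varphi_{s,\theta}(x):=\max_{|y|\leq R}\{x\cdot y-\varphi^*(y)+\theta v_s(y)\},\qquad w_{s,\theta}:=\frac1s\,v_s\circ\nabla\varphi_{s,\theta}.
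\]
Then $\varphi_{s,\theta}\in\cC$, $\varphi_{s,0}=\varphi$ and $\varphi_{s,1}=\varphi^s$. Also $\|\varphi_{s,\theta}-\varphi\|_\infty\leq\|\varphi^s-\varphi\|_\infty\to0$.

The function $\Phi(x,\theta):=\varphi_{s,\theta}(x)$ is jointly convex and Lipschitz. Where $\varphi_{s,\theta}$ is differentiable, the maximizer is unique and equals $\nabla\varphi_{s,\theta}(x)$. Thus, for each $\theta$, we have $\partial_\theta\Phi=sw_{s,\theta}$ a.e. In particular, $w_{s,\theta}$ is nondecreasing in $\theta$, and
\[
w_s:=\frac{\varphi^s-\varphi}s=\int_0^1w_{s,\theta}\,d\theta.
\]
Consider the convex function
\[
k_s(\theta):=\frac1{s^2}\int_\Omega(\varphi_{s,\theta}-\varphi-\theta sw_{s,0})\,dx,\qquad k_s'(\theta)=\frac1s\int_\Omega(w_{s,\theta}-w_{s,0})\,dx.
\]
It satisfies $k_s(0)=k_s'(0)=0$. We claim that, as measures on $(0,1)$,
\begin{equation}\label{eq:second}
k_s''(d\theta)\geq J_{\varphi_{s,\theta}}(w_{s,\theta})\,d\theta.
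\end{equation}
Let $b\in C_c^\infty(\Omega;\R^d)$. The Hessian measure of $\Phi$ is nonnegative on the vector $(b,-1/s)$, which gives
\[
s^{-2}\partial_\theta^2\Phi\geq2b\cdot\nabla w_{s,\theta}-\nabla_x^2\Phi[b].
\]
Integrate in $x$, and take the supremum in \eqref{eq:dual} over a countable dense family of $b$. This proves \eqref{eq:second}.

\textbf{Step 2.} We bound $w_s$. Put $a_s:=k_s'(1)$. Both $(\nabla\varphi)_\#dx$ and $(\nabla\varphi^s)_\#((1-sh)\,dx)$ equal $\sigma$, so $\int w_{s,0}\,dx=\int w_{s,1}(1-sh)\,dx$. Together with monotonicity in $\theta$, this gives
\begin{equation}\label{eq:close}
a_s=\ip{w_{s,1}}h,\qquad\|w_{s,\theta}-w_s\|_1\leq\|w_{s,1}-w_{s,0}\|_1=sa_s.
\end{equation}
By \eqref{eq:second}, $\int_0^1J_{\varphi_{s,\theta}}(w_{s,\theta})\,d\theta\leq a_s$. Since $w_s$ has mean zero, Lemma \ref{lem:basic}(3) yields $\|w_s\|_2\leq C\sqrt{a_s}$. Hence
\[
a_s\leq\ip{w_s}h+s\|h\|_\infty a_s\leq C\|h\|_2\sqrt{a_s}+\tfrac12a_s.
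\]
So $a_s$ and $\|w_s\|_2$ are bounded.

From now on, let $s\downarrow0$ along a sequence for which $w_s$ converges weakly in $L^2$, say to $\bar w$. By \eqref{eq:close}, $w_{s,\theta}\to\bar w$ as distributions for every $\theta$.

\textbf{Step 3.} We identify $\bar w$ and the limit of $k_s$. For $0\leq\theta<1$,
\[
k_s(1)-k_s(\theta)=\int_0^1\big[(1-\tau)-(\theta-\tau)_+\big]\,k_s''(d\tau).
\]
The weight is nonnegative and has integral $(1-\theta^2)/2$. By \eqref{eq:second}, Lemma \ref{lem:basic}(1) and Fatou's lemma,
\begin{equation}\label{eq:klower}
\liminf_{s\downarrow0}\big(k_s(1)-k_s(\theta)\big)\geq\frac{1-\theta^2}2J(\bar w).
\end{equation}
As $k_s(1)\leq a_s$, this shows that $\bar w\in\cD_\varphi$.

The definition \eqref{eq:gap} can be written as $s^{-2}G_s=\ip{w_s}h-k_s(1)$. Apply Lemma \ref{lem:transport} with $u=w_h$, and then \eqref{eq:klower} with $\theta=0$:
\[
\tfrac12J(w_h)\leq\ip{\bar w}h-\limsup_{s\downarrow0}k_s(1)\leq\ip{\bar w}h-\tfrac12J(\bar w)=\tfrac12J(w_h)-\tfrac12J(\bar w-w_h).
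\]
Both $\bar w$ and $w_h$ have mean zero. It follows that $\bar w=w_h$ and $\limsup k_s(1)=\frac12J(w_h)$. Returning to \eqref{eq:klower}, we obtain
\begin{equation}\label{eq:kupper}
\limsup_{s\downarrow0}k_s(\theta)\leq\frac{\theta^2}2J(w_h),\qquad0<\theta<1.
\end{equation}

\textbf{Step 4.} We bound $J^+(w_h)$. Fix $s$ and $\theta$. Mollify $(\varphi^s)^*$ to get smooth convex functions $\psi_{1,n}$ that converge to it uniformly and have gradients in $\Ob$. Apply Lemma \ref{lem:cofactor} to $\varphi_n$ and $\psi_{1,n}$.

The functions $\varphi_n^*-\psi_{1,n}$ converge uniformly to $v_s$. Hence the smooth functions $s^{-1}(\varphi_n^*-\psi_{1,n})\circ\nabla\varphi_n$ converge to $w_{s,0}$, boundedly and a.e. The right side in Lemma \ref{lem:cofactor} converges to $s^2k_s(\theta)$. Thus
\[
J^+(w_{s,0})\leq\frac{2k_s(\theta)}{\theta^2(1-\theta)^{d-1}}.
\]
Let $s\downarrow0$ and then $\theta\downarrow0$. By \eqref{eq:kupper},
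\begin{equation}\label{eq:final}
\limsup_{s\downarrow0}J(w_{s,0})\leq\limsup_{s\downarrow0}J^+(w_{s,0})\leq J(w_h).
\end{equation}
The means of $w_{s,0}$ tend to zero by \eqref{eq:close}. Lemma \ref{lem:basic}(3) therefore shows that $w_{s,0}\to w_h$ strongly in $L^2$. Lower semicontinuity gives $J^+(w_h)\leq J(w_h)$.

\textbf{Step 5.} We conclude by density. If $u\in\cD_\varphi$ satisfies $J(u,w_h)=0$ for all $h$, then $\ip uh=0$ for all continuous $h$ of mean zero, so $u$ is constant. Hence the functions $w_h+c$, with $c\in\R$, are dense in $\cD_\varphi$. Lower semicontinuity of $J^+$ now gives $J^+\leq J$ on all of $\cD_\varphi$. This proves (1).

For (2), note that a sequence $\varphi_n$ as in (1) exists by mollification. By \eqref{eq:final}, $w_{s,0}=s^{-1}v_s\circ\nabla\varphi$ converges to $w_h$ in $\cD_\varphi$. So the functions $v\circ\nabla\varphi$ with $v$ Lipschitz are dense. By Lemma \ref{lem:basic}(4), mollifying $v$ approximates $v\circ\nabla\varphi$ weakly in $\cD_\varphi$. This suffices, because the weak and strong closures of a subspace agree.
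\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\pi_n$, $p_x^n$ and $\varphi_n$ denote the bridge, its conditional laws and its first potential for $(\mu_n,\nu_n,\eps_n)$. Then
\[
\E_{\pi_n}|Y-\nabla\varphi_n(X)|^2=\eps_n\int\Delta\varphi_n\,d\mu_n\leq C\eps_n.
\]
Thus $(\nabla\varphi_n)_\#\mu_n\to\nu$. By (S),
\begin{equation}\label{eq:potconv}
\|\varphi_n-\varphi\|_\infty\to0,\qquad\E_{\pi_n}|Y-\nabla\varphi(X)|^2\to0.
\end{equation}

\textbf{Step 1.} We prove (1). By passing to subsequences, we may assume that $\cE_n(w_n)$ is bounded. Take the minimizer $v_n$ in \eqref{eq:Eeps}, and define $\widetilde w_n$ and $e_n$ as in Lemma \ref{lem:cramer}. Then $\int f_ne_n\,dx=\cE_n(w_n)$, so
\begin{equation}\label{eq:smoothing}
\int f_n\,d\Gamma_{\varphi_n}(\widetilde w_n)\leq\cE_n(w_n),\qquad\|w_n-\widetilde w_n\|_{L^2(\mu_n)}^2\leq\eps_n\cE_n(w_n).
\end{equation}
The densities $f_n$ converge uniformly to $f$, which is bounded below. Both claims now follow from Lemma \ref{lem:basic}(1) and (3).

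\textbf{Step 2.} We prove (2). Theorem \ref{thm:recovery} gives smooth $w_n\to w$ with $J_{\varphi_n}(w_n)\to J_\varphi(w)$. Consider the measure $dx\,p_x^n(dy)$ on $\Omega\times\R^d$. Its first marginal is Lebesgue measure. Its conditional density given $y$ is
\[
m_y(x)\propto\exp\big((x\cdot y-\varphi_n(x))/\eps_n\big),\qquad x\in\Omega,
\]
which is log-concave. Put $v_n(y):=\int w_nm_y\,dx$, and define $\widetilde w_n$ and $e_n$ from $w_n$ and $v_n$ as in Lemma \ref{lem:cramer}.

By \eqref{eq:BL}, $\Var_{m_y}(w_n)\leq\eps_n\int m_y\,d\Gamma_{\varphi_n}(w_n)$. Integrating against the second marginal gives $\int e_n\,dx\leq J_{\varphi_n}(w_n)$. Hence
\begin{equation}\label{eq:total}
\limsup_{n\to\infty}\int e_n\,dx\leq\Gamma_\varphi(w)(\Omega).
\end{equation}
Lemma \ref{lem:cramer} shows that $\widetilde w_n\to w$ and $\Gamma_{\varphi_n}(\widetilde w_n)\leq e_n\,dx$. By Lemma \ref{lem:basic}(1) with $\chi=\max f-f$,
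\[
\liminf_{n\to\infty}\int(\max f-f)\,e_n\,dx\geq\int(\max f-f)\,d\Gamma_\varphi(w).
\]
Combining this with \eqref{eq:total} gives $\limsup\int fe_n\,dx\leq\cE(w)$. Finally, $\cE_n(w_n)\leq\int f_ne_n\,dx$ by \eqref{eq:Eeps}. So $\limsup\cE_n(w_n)\leq\cE(w)$, and (1) supplies the matching lower bound.
\end{proof}

\section{Small Temperature Spectrum and the Linearized Monge--Amp\`ere Equation}\label{sec:applications}
We now state the consequences of Theorem \ref{thm:main}. Their proofs are in Section \ref{sec:proofs}.

The map $v\mapsto v\circ\nabla\varphi$ is an isometry from $L^2(\nu)$ into $L^2(\mu)$. By Theorem \ref{thm:recovery}(2), its range is the closure of $\cD_\varphi$. Hence $\cE$ is a closed, densely defined form on $L^2(\nu)$, and it is the closure of \eqref{eq:form}. Let $L$ be the nonpositive self-adjoint operator on $L^2(\nu)$ defined by
\[
\cE(v,u)=-2\int u\,Lv\,d\nu.
\]
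When $f$ and $\varphi$ are smooth, integration by parts gives $Lv=\frac12\mathrm{Tr}(\nabla^2\varphi\,\nabla^2v)+\frac12\nabla\log f\cdot\nabla v$ in the interior. This is the generator of \eqref{eq:MLD}. In general, smooth functions need not belong to the domain of $L$, as \eqref{eq:example} shows. We therefore express convergence through the resolvents on $L^2(\mu)$,
\[
\cR_{\eps,\nu}:=\big(I+\eps^{-1}(I-Q_\eps)\big)^{-1},\qquad\cR_\nu:=(I-2L)^{-1}P.
\]

\begin{theorem}\label{thm:process}
Fix $\mu$ as in Assumption \ref{ass:main}. The following hold, with $\nu$ ranging over all probability measures on $\{|y|\leq R\}$.
\begin{itemize}
\item[(1)] Each $\cR_\nu$ is compact. The map $\nu\mapsto\cR_\nu$ is continuous from the weak topology to the operator norm, and
\[
\lim_{\eps\downarrow0}\sup_\nu\|\cR_{\eps,\nu}-\cR_\nu\|=0.
\]
\item[(2)] If $\eps\downarrow0$ and the integers $k=k(\eps)$ satisfy $2k\eps\to t>0$, then $\sup_\nu\|Q_\eps^k-e^{tL}P\|\to0$.
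\item[(3)] The semigroup $e^{tL}$ is that of a conservative Hunt process on the support of $\nu$, reversible with respect to $\nu$. The finite dimensional distributions of $(Y_{\lfloor t/2\eps\rfloor},t\geq0)$ converge to those of this process started from $\nu$.
\end{itemize}
\end{theorem}

Let $1=q_0(\eps)>q_1(\eps)\geq\cdots\geq0$ be the eigenvalues of $Q_\eps$, with multiplicity. Let $0=\lambda_0\leq\lambda_1\leq\cdots$ be those of $-2L$, with $\lambda_j=+\infty$ if $j\geq\dim L^2(\nu)$.

The Sinkhorn algorithm applies the two formulas in \eqref{eq:system} alternately. Its local convergence rate is the spectral radius of the derivative of one full iteration at $\varphi_\eps$, acting on $C(\Ob)/\R$. See \cite{Kni08} for the matrix case.

\begin{corollary}\label{cor:sinkhorn}
Under Assumption \ref{ass:main}, $(1-q_j(\eps))/\eps\to\lambda_j$ for every $j$. If $\nu$ is not a point mass, the local convergence rate of the Sinkhorn algorithm is
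\[
q_1(\eps)=1-\lambda_1\eps+o(\eps),\qquad\lambda_1=\inf_{v\in C^\infty(\R^d),\ \Var_\nu(v)>0}\frac{\cE(v\circ\nabla\varphi)}{\Var_\nu(v)}\in(0,\infty).
\]
\end{corollary}

In example \eqref{eq:example}, the first nonconstant eigenfunction is $\cos(\omega x)$ on $(0,\frac12)$, extended antisymmetrically about $\frac12$. So $\lambda_1=\omega^2$, where $\omega\in(0,\pi)$ solves $\omega\tan(\omega/2)=2/\ell$. As the distance $\ell$ between the two clusters grows from zero, $\lambda_1$ decreases from $\pi^2$, and it is asymptotic to $4/\ell$.

The last theorem concerns optimal transport at zero temperature.

\begin{theorem}\label{thm:linear}
Let $\nu$ be as in Assumption \ref{ass:main}. Let $s\mapsto f_s\in C(\Ob)$ and $s\mapsto g_s\in L^\infty(\nu)$ be $C^1$ curves on an open interval, each bounded away from zero, such that $\mu_s=f_s\,dx$ and $\nu_s=g_s\nu$ are probability measures. Let $\varphi_s$ be the Brenier potential from $\mu_s$ to $\nu_s$, with $\int_\Omega\varphi_s\,dx=0$, and let $\cE^{(s)}$ be the corresponding form.

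Then $s\mapsto\varphi_s$ is $C^1$ with values in $L^2(\Omega)$. Its derivative is the unique element of $\cD_{\varphi_s}$ with Lebesgue integral zero such that
\begin{equation}\label{eq:weakLMA}
\cE^{(s)}(\dot\varphi_s,u)=\int u\left(\frac{\dot g_s}{g_s}\circ\nabla\varphi_s-\frac{\dot f_s}{f_s}\right)d\mu_s\qquad\text{for all }u\in\cD_{\varphi_s}.
\end{equation}
Moreover, the derivatives in $s$ of the entropic potentials converge to $\dot\varphi_s$ in $L^2(\Omega)$ as $\eps\downarrow0$, locally uniformly in $s$.
\end{theorem}

Let $\mathbb W_2$ denote the quadratic Wasserstein distance. When $g_s=1$, Kantorovich duality gives $\frac d{ds}\frac12\mathbb W_2^2(\mu_s,\nu)=\int(\frac12|x|^2-\varphi_s)\dot f_s\,dx$. Taking $u=\dot\varphi_s$ in \eqref{eq:weakLMA} then yields the following.

\begin{corollary}
If $f_s$ is affine in $s$, then $s\mapsto\frac12\mathbb W_2^2(\mu_s,\nu)$ is $C^2$ for every compactly supported $\nu$. Its second derivative is $\cE^{(s)}(\dot\varphi_s)$.
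\end{corollary}

\subsection{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:process}]
Compactness of $\cR_\nu$ follows from Lemma \ref{lem:basic}(3). Let $\eps_n\to0$ and $\nu_n\to\nu$, and let $u_n\to u$ weakly in $L^2(\mu)$. The function $w_n:=\cR_{\eps_n,\nu_n}u_n$ minimizes
\[
w\mapsto\cE_n(w)+\int(w^2-2u_nw)\,d\mu.
\]
Comparison with $w=0$ bounds its norm and its energy. By Theorem \ref{thm:main}(1), the sequence $(w_n)$ is precompact. By both parts of that theorem, every limit point minimizes $\cE(w)+\int(w^2-2uw)\,d\mu$. Thus $w_n\to\cR_\nu u$.

Since $\cR_\nu$ is compact, $\cR_\nu u_n\to\cR_\nu u$ as well. Every bounded sequence in $L^2(\mu)$ has a weakly convergent subsequence, so
\begin{equation}\label{eq:normres}
\|\cR_{\eps_n,\nu_n}-\cR_\nu\|\to0.
\end{equation}
Applying \eqref{eq:normres} to a constant sequence of targets, we can choose $\eps_n'\to0$ with $\|\cR_{\eps_n',\nu_n}-\cR_{\nu_n}\|\leq1/n$. Applying it again gives $\cR_{\nu_n}\to\cR_\nu$. The set of targets is weakly compact, so uniform convergence follows. This proves (1).

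For (2), let $F(r)=\exp(-t(r^{-1}-1)/2)$ on $(0,1]$, and $F(0)=0$. This function is continuous, and $F(\cR_\nu)=e^{tL}P$. Approximating $F$ by polynomials, (1) gives $\sup_\nu\|F(\cR_{\eps,\nu})-e^{tL}P\|\to0$. By the spectral theorem,
\[
\|Q_\eps^k-F(\cR_{\eps,\nu})\|\leq\sup_{0\leq\lambda\leq1/\eps}\big|(1-\eps\lambda)^k-e^{-t\lambda/2}\big|\to0.
\]

By (2), $e^{tL}$ preserves positivity and constants. Hence $\frac12\cE$ is a conservative Dirichlet form on $L^2(\nu)$. By Theorem \ref{thm:recovery}(2), it is regular on the support of $\nu$, so it has an associated Hunt process \cite[Theorem 7.2.1]{FOT11}.

By \eqref{eq:potconv}, we may replace $Y_k$ by $\nabla\varphi(X_k)$ in the finite dimensional distributions. Let $u_j=v_j\circ\nabla\varphi$, with $v_j$ bounded and continuous. For $k_0<\dots<k_m$, the Markov property gives
\[
\E\prod_{j=0}^mu_j(X_{k_j})=\int u_0\,Q_\eps^{k_1-k_0}\big(u_1\cdots Q_\eps^{k_m-k_{m-1}}u_m\big)\,d\mu.
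\]
Multiplication by $u_j$ preserves the range of $P$. So (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sinkhorn}]
The min--max principle gives
\[
\left|\frac1{1+(1-q_j(\eps))/\eps}-\frac1{1+\lambda_j}\right|\leq\|\cR_{\eps,\nu}-\cR_\nu\|,
\]
which proves the first claim.

The derivatives of the two maps in \eqref{eq:system} are the negatives of the two conditional expectations under $\pi_\eps$. So the derivative of one Sinkhorn iteration is $Q_\eps$. This operator is compact on $C(\Ob)$ and maps $L^2(\mu)$ into $C(\Ob)$. Its spectral radius on $C(\Ob)/\R$ is therefore $q_1(\eps)$.

The formula for $\lambda_1$ follows from Theorem \ref{thm:recovery}(2). It is positive by Lemma \ref{lem:basic}(3), and finite by Lemma \ref{lem:basic}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Put $h_s=\dot f_s/f_s$ and $k_s=\dot g_s/g_s$. Let $\varphi_{\eps,s}$ be the first entropic potential for $(\mu_s,\nu_s)$, with Lebesgue integral zero. The operator $I-Q_\eps$ is invertible on $C(\Ob)/\R$, since $Q_\eps$ is compact and has a positive kernel. By the implicit function theorem, $s\mapsto\varphi_{\eps,s}$ is $C^1$. Differentiating \eqref{eq:system} gives
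\[
\dot\psi_{\eps,s}=\E[\eps h_s(X)-\dot\varphi_{\eps,s}(X)|Y],\qquad\dot\varphi_{\eps,s}=\E[\eps k_s(Y)-\dot\psi_{\eps,s}(Y)|X].
\]
Hence $\eps^{-1}(I-Q_\eps)\dot\varphi_{\eps,s}=\E[k_s(Y)|X]-Q_\eps h_s$.

Let $\eps_n\to0$ and $s_n\to s$. Write $\pi_n,Q_n,\cE_n$ for the corresponding objects. The last identity says that $z_n:=\dot\varphi_{\eps_n,s_n}$ minimizes $\cE_n(u)-2\ell_n(u)$, where
\[
\ell_n(u):=\E_{\pi_n}[k_{s_n}(Y)u(X)]-\int h_{s_n}\,Q_nu\,d\mu_{s_n}.
\]
We have $\ell_n(1)=0$ and $|\ell_n(u)|\leq C\|u\|_2$. By \eqref{eq:smoothing} and Lemma \ref{lem:basic}(3), $\|u\|_2^2\leq C\cE_n(u)$ for all $u$ with Lebesgue integral zero, uniformly in $n$. Thus $\|z_n\|_2$ and $\cE_n(z_n)$ are bounded. By Theorem \ref{thm:main}(1), the sequence $(z_n)$ is precompact.

Let $\ell(u)$ denote the right side of \eqref{eq:weakLMA}. We claim that $\ell_n(u_n)\to\ell(u)$ whenever $u_n\to u$ in $L^2$ with $\cE_n(u_n)$ bounded. For the second term of $\ell_n$, note that $Q_nu_n\to u$ by \eqref{eq:smoothing}. For the first term, we may replace $k_{s_n}$ by $k_s$. If $k_s$ is continuous, convergence follows from \eqref{eq:potconv}. The general case follows by approximating $k_s$ in $L^2(\nu)$, since $\nu_{s_n}\leq C\nu$.

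By Theorem \ref{thm:main}, every limit point of $(z_n)$ therefore minimizes $\cE^{(s)}(u)-2\ell(u)$. There is exactly one minimizer $z(s)$ with Lebesgue integral zero, and it is characterized by \eqref{eq:weakLMA}. We have shown that $\dot\varphi_{\eps_n,s_n}\to z(s)$ whenever $(\eps_n,s_n)\to(0,s)$. It follows that $z$ is continuous and that $\dot\varphi_{\eps,s}\to z(s)$ locally uniformly in $s$. Using \eqref{eq:potconv}, we may let $\eps\downarrow0$ in
\[
\varphi_{\eps,s'}-\varphi_{\eps,s}=\int_s^{s'}\dot\varphi_{\eps,\tau}\,d\tau.
\]
This gives $\varphi_{s'}-\varphi_s=\int_s^{s'}z(\tau)\,d\tau$, and proves the theorem.
\end{proof}

\end{document}
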